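\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\renewcommand{\H}{\mathbb{H}}
\newcommand{\B}{\mathbb{B}}
\providecommand{\G}{}\renewcommand{\G}{\mathbb{G}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ep}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{deff}[teo]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Area formula in arbitrary codimension]{Area formula for level sets of arbitrary codimension in Heisenberg and stratified groups}
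\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an area formula for the spherical measure of intrinsically regular level sets whose tangent subgroups are stratified, but need not have a complementary subgroup. In Heisenberg groups this determines, in every codimension, exactly which tangent subgroups guarantee the area formula. We also show that the formula holds, with no algebraic assumption, for almost every level set of a Lipschitz mapping between stratified groups. This gives the coarea formula for all such mappings. The homogeneous distance is arbitrary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic task of Geometric Measure Theory in stratified groups is to express the spherical measure of a submanifold as the integral of a Jacobian. For submanifolds that are regular only in the intrinsic sense, this is usually done by writing them as graphs with respect to a factorization of the group. In the Heisenberg group $\H^n$, this restricts the theory of level sets to codimension at most $n$. In this paper we compute the area of level sets without using a factorization.

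Let $\G$ be a stratified group of homogeneous dimension $Q$, with a homogeneous distance $d$, and let $\Omega\subset\G$ be open. We call $\Sigma=f^{-1}(0)$ a \emph{regular level set} if $f\in C^1_h(\Omega,\R^k)$ and the Pansu differential $Df(x)$ is surjective at every $x\in\Sigma$. Its \emph{tangent subgroup} at $x$ is $\ker Df(x)$. We set $N=Q-k$ and assume $N>0$.

If $\G=\H^n$ and $k\le n$, then $\Sigma$ is locally an intrinsic graph with respect to a factorization $\W\rtimes\V$, \cite{FSSC07}. Denoting by $\Phi$ the graph map, Corni and Magnani \cite[Theorem~1.1]{CM1} proved that
\begin{equation}\label{eq:CM}
\int_\Sigma\varphi\,\beta_d(\ker Df)\,d\cS^N=c(\W,\V)\int\Big(\varphi\,\frac{J_Hf}{J_\V f}\Big)\circ\Phi\ d\lambda_\W .
\end{equation}
Here $\cS^N$ is the spherical measure, $\beta_d$ is the spherical factor (Section~\ref{s:measures}) and $\lambda_\W$ is the Lebesgue measure of $\W$. The functions $J_Hf$ and $J_\V f$ are the Jacobians of $Df$ and $Df|_\V$, and $c(\W,\V)$ is the constant Jacobian of $(w,v)\mapsto wv$. The change of variables $v\mapsto f(wv)$ on each coset of $\V$ turns \eqref{eq:CM} into
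\begin{equation}\label{eq:area}
\int_\Sigma\varphi\,\beta_d(\ker Df)\,d\cS^N=\lim_{\tau\to0^+}\frac1{\omega_k\tau^k}\int_{\{|f|<\tau\}}\varphi\,J_Hf\,dx\qquad\text{for all }\varphi\in C_c(\Omega),
\end{equation}
where $\omega_k$ is the volume of the unit ball of $\R^k$. In this form the area formula makes sense in every codimension.

Area formulas are now known for much larger classes of intrinsic graphs, \cite{AM,CM2,JNGV,Vit}. In all of them the tangent subgroup is \emph{complemented}, meaning that it has a complementary homogeneous subgroup. This never happens for regular level sets in $\H^n$ when $k>n$. In high codimension, Kozhevnikov \cite{Koz1,Koz2} found regular level sets of zero and of infinite measure. He asked in \cite[Section~1.1]{Koz1} whether irregular level sets occur whenever the complement is missing.

Our first result shows that they do not. We call a homogeneous subgroup \emph{stratified} if it is generated by its horizontal vectors.

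\begin{teo}[Area formula]\label{t:area}
Let $\Sigma=f^{-1}(0)$ be a regular level set in a stratified group, with $f\in C^1_h(\Omega,\R^k)$. Assume that for every $x\in\Sigma$ the subgroup $\ker Df(x)$ is stratified or complemented. Then $\cS^N\res\Sigma$ is locally finite in $\Omega$, it is positive on nonempty relatively open subsets of $\Sigma$, and \eqref{eq:area} holds.
\end{teo}

The stratified case is the new one. In $\H^n$ it covers an open and dense set of tangent subgroups in each codimension $n<k\le 2n-2$. The simplest example is a level set of codimension four in $\H^3$ that is tangent to a copy of $\H^1$. In Heisenberg groups no further tangent subgroup can be allowed.

\begin{teo}\label{t:heis}
Let $1\le k\le 2n$ and let $\W\subset\H^n$ be a vertical subgroup of codimension $k$. The following conditions are equivalent.
\begin{enumerate}
\item Formula \eqref{eq:area} holds in a neighbourhood of $0$ for every $\R^k$-valued $C^1_h$ mapping $f$ with $f(0)=0$ and $\ker Df(0)=\W$.
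\item Either $k\le n$, or $\W$ is not commutative.
\end{enumerate}
If (2) fails, there are two regular level sets whose tangent subgroup is $\W$ at every point. For the first, $\cS^N(\Sigma)=0$ and the averages in \eqref{eq:area} are unbounded. For the second, $\cS^N$ is infinite on every nonempty relatively open subset of $\Sigma$.
\end{teo}

Our last theorem shows that such level sets are always exceptional. It needs no assumption on the groups or on the kernel, and no continuity of the differential. We write $J(Df)=\sqrt{\det(Df\,Df^*)}$, which equals $J_Hf$ when the target is $\R^k$.

\begin{teo}[Area of almost every level set and coarea formula]\label{t:coarea}
Let $\G$ and $\M$ be stratified groups of homogeneous dimensions $Q>Q_\M$, and let $N=Q-Q_\M$. Let $E\subset\G$ be measurable and let $f:E\to\M$ be Lipschitz. For a.e.\ $y\in\M$, the differential $Df$ exists and is surjective $\cS^N$-a.e.\ on $f^{-1}(y)$, and
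\begin{equation}\label{eq:areaae}
\int_{f^{-1}(y)}\varphi\,\beta_d(\ker Df)\,d\cS^N=\lim_{\tau\to0^+}\frac1{|B(y,\tau)|}\int_{f^{-1}(B(y,\tau))}\varphi\,J(Df)\,dx
\end{equation}
for all $\varphi\in C_c(\G)$. Moreover, for every measurable $h:E\to[0,\infty]$,
\begin{equation}\label{eq:coarea}
\int_Eh\,J(Df)\,dx=\int_\M\int_{f^{-1}(y)}h\,\beta_d(\ker Df)\,d\cS^N\,dy .
\end{equation}
\end{teo}

In this generality, only Magnani's coarea inequality \cite{Mag02} was available; see also the conditional reverse inequality of \cite{Cor}. Equality was known for real-valued mappings \cite{Mag05}, for mappings $\H^n\to\R^k$ with $k\le n$ \cite{Mag11}, for $C^1_h$ mappings with complemented kernels \cite{JNGV}, and under additional smoothness \cite{KV,Koz1,MST}. Recently Antonelli and Young \cite{AY} proved it for Lipschitz mappings $\H^n\to\R^{2n}$, leaving the range $n<k<2n$ open. Theorem~\ref{t:coarea} includes that range.

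We now describe the proofs. As in \cite{CM1}, the spherical measure is identified by blowing up an auxiliary measure. The difficulty is to construct this measure. We approximate the level set by smooth ones, one for each scale, and differentiate their area with respect to the scale. By Lemma~\ref{l:var}, the only term that can fail to be integrable is \emph{quadratic} in the deviation from flatness.

For Theorem~\ref{t:coarea}, this term is controlled by a square function estimate in $\G$. The idea that Dorronsoro's theorem controls almost every fibre comes from \cite{AY}, where it is applied to the symplectic area of curves. For Theorem~\ref{t:area}, we need a square function estimate on one given level set, whose measure is not yet known to be finite. We obtain it by induction on scales, transferring the estimate from the tangent subgroup. This is the only point where the tangent subgroup has to be stratified. The use of squared flatness coefficients follows the Euclidean theory, \cite{DS,DT}; for hypersurfaces of $\H^n$ with $n\ge2$, a related estimate is proved in \cite{CLY}. The examples in Theorem~\ref{t:heis} adapt Kozhevnikov's lacunary curves. We do not claim that the assumption of Theorem~\ref{t:area} is necessary outside Heisenberg groups.

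\section{Definitions and preliminary results}

\subsection{Stratified groups and differentiability}

We identify a stratified group with its Lie algebra $\G=V_1\oplus\dots\oplus V_\iota$, so that $x^{-1}=-x$. We denote by $x^{(j)}$ the component of $x$ in $V_j$ and by $\delta_r$ the dilations. We fix a scalar product with an orthonormal basis $X_1,\dots,X_q$, where $X_i\in V_{n_i}$ and $X_1,\dots,X_m$ span $V_1$. We regard the $X_i$ as left invariant vector fields and write $\nabla=(X_1,\dots,X_m)$. Lebesgue measure is bi-invariant, and $Q=\sum n_i$. The same conventions apply to the target $\M$, whose dimension is $p$. We always assume $N=Q-Q_\M>0$.

The distance $d$, with closed balls $\B(x,r)$, is only used to define $\cS^N$, $\beta_d$ and the Federer density. Everything else refers to the Carnot--Carath\'eodory distance $d_c$, with open balls $B(x,r)$ and $\|x\|=d_c(x,0)$.

An \emph{h-homomorphism} is a group homomorphism that commutes with dilations. It is linear and preserves the layers. A mapping $f$ is \emph{differentiable} at $x$ if there is an h-homomorphism $Df(x)$ with
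\[
d_c\big(f(x)^{-1}f(z),Df(x)(x^{-1}z)\big)=o(d_c(x,z))\qquad\text{as }z\to x.
\]
It is of class $C^1_h$ on an open set if $Df$ exists and is continuous there. We use two known facts on Lipschitz mappings. The first is Pansu's theorem for measurable domains, \cite{Pan,Mag01}. The second is a case of the coarea inequality \cite[Theorem~2.6]{Mag02}.

\begin{teo}\label{t:known}
Let $E\subset\G$ be measurable and let $f:E\to\M$ be Lipschitz. Then $f$ is differentiable a.e.\ in $E$. If $E_0\subset E$ is measurable and $Df$ is not surjective at a.e.\ point of $E_0$, in particular if $E_0$ is negligible, then $\cS^N(E_0\cap f^{-1}(y))=0$ for a.e.\ $y\in\M$.
\end{teo}

\subsection{Measures and blow-ups}\label{s:measures}

We set
\[
\cS^N(S)=\sup_{\tau>0}\,\inf\Big\{\sum_jr_j^N:\ S\subset\bigcup_j\B(x_j,r_j),\ r_j\le\tau\Big\}.
\]
For a homogeneous subgroup $\W$, let $\lambda_\W$ be its Lebesgue measure, regarded as a measure on $\G$. The \emph{spherical factor} is $\beta_d(\W)=\max_{z\in\B(0,1)}\lambda_\W(\B(z,1))$. It lies between two positive constants independent of $\W$. For a Radon measure $\nu$ we write $\nu(\varphi)=\int\varphi\,d\nu$, and we define its rescalings and its \emph{Federer density} by
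\[
\nu^{x,r}(\varphi)=r^{-N}\int\varphi(\delta_{1/r}(x^{-1}z))\,d\nu(z),\qquad
\theta^N(\nu,x)=\limsup_{r\to0}\sup_{z\in\B(0,1)}\nu^{x,r}(\B(z,1)).
\]
The measure-theoretic area formula \cite[Theorem~7.2]{Mag19} states that $\theta^N(\nu,\cdot)$ is Borel and that $\nu\res S=\theta^N(\nu,\cdot)\,\cS^N\res S$, provided $S$ is Borel, $\cS^N(S)<\infty$ and $\nu\res S\ll\cS^N$. The next lemma is an abstract form of the upper blow-up of \cite{CM1}.

\begin{lem}\label{l:blow}
Let $\nu$ be a Radon measure on an open set containing the Borel set $S$. Assume that for every $x\in S$ there is a homogeneous subgroup $\W_x$ such that $\nu^{x,r}\rightharpoonup\lambda_{\W_x}$ as $r\to0$. Then $\nu\res S=\beta_d(\W_x)\,\cS^N\res S$.
\end{lem}

\begin{proof}
Let $x\in S$ and $t>1$. If $r_j\to0$ and $z_j\to z$ in $\B(0,1)$, then
\[
\limsup_j\nu^{x,r_j}(\B(z_j,1))\le\lambda_{\W_x}(\B(z,t)).
\]
Conversely, for every $z\in\B(0,1)$,
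\[
\theta^N(\nu,x)\ge t^{-N}\liminf_{r\to0}\nu^{x,r}(\B(z,t))\ge t^{-N}\lambda_{\W_x}(\B(z,1)).
\]
Letting $t\to1$ gives $\theta^N(\nu,x)=\beta_d(\W_x)$. This is bounded above and away from zero, so $\nu$ and $\cS^N$ are comparable on $S$ by \cite[2.10.17--2.10.19]{Fed}. Hence the measure-theoretic area formula applies locally.
\end{proof}

\subsection{Level sets of smooth mappings}

For a linear map $T:\G\to\M$ we define
\[
J(T)=\Big(\sum_I(\det T_I)^2\Big)^{1/2},
\]
where $T_I$ is the submatrix with columns in $I$, and $I$ ranges over the sets of $p$ indices with $\sum_{i\in I}n_i=Q_\M$. For $r>0$ and every linear automorphism $\Gamma$ of $\M$,
\begin{equation}\label{eq:J}
J(\Gamma T)=|\det\Gamma|\,J(T),\qquad J(\delta_{1/r}T\delta_r)=J(T).
\end{equation}
If $T$ preserves the layers, the omitted minors vanish and $J(T)=\sqrt{\det TT^*}$.

Let $g$ be a smooth $\M$-valued mapping, not necessarily contact. Let $Tg(x)$ be the classical differential of $w\mapsto g(x)^{-1}g(xw)$ at $w=0$, and set $Jg=J(Tg)$. If $\M=\R^k$, then $Jg=J_Hg$ only depends on $\nabla g$. On an open set where $Jg>0$, the mapping $g$ is a submersion. The classical coarea formula then gives smooth measures $\mu_g^y$ on $g^{-1}(y)$, depending smoothly on $y$ and characterized by
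\begin{equation}\label{eq:mug}
\int\varphi\,h(g)\,Jg\,dx=\int_\M h(y)\,\mu_g^y(\varphi)\,dy
\end{equation}
for all test functions $\varphi$ and $h$. By \eqref{eq:J},
\begin{equation}\label{eq:scale}
(\mu_g^y)^{x,r}=\mu^0_{\tilde g},\qquad\text{where }\tilde g(z)=\delta_{1/r}\big(y^{-1}g(x\delta_rz)\big).
\end{equation}
If $L$ is a surjective h-homomorphism, then $\mu_L^0=\lambda_{\ker L}$. By the classical implicit function theorem, $\mu_g^0\rightharpoonup\lambda_{\ker L}$ when $g\to L$ in the Euclidean $C^1$ topology.

\begin{lem}[First variation]\label{l:var}
Let $g_t(x)$ be smooth on an open subset of $\G\times\R$, with $Jg_t>0$ and velocity $v_t(x)=\partial_s|_{s=t}\,g_t(x)^{-1}g_s(x)$. Let $\Psi(x,t,T)$ be smooth and invariant under $T\mapsto\Gamma T$. Set $F=\Psi J$ and $F_{ai}=\partial F/\partial T_{ai}$. Assume that, locally in $t$, the points $(x,t)$ in the support of $\Psi$ with $g_t(x)=y$ form a compact set. Then
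\begin{equation}\label{eq:var}
\frac d{dt}\int\Psi(x,t,Tg_t)\,d\mu^y_{g_t}=\int\Big(\partial_t\Psi-\frac1{Jg_t}\sum_{a,i}v_t^a\,X_i\big[F_{ai}(x,t,Tg_t(x))\big]\Big)\,d\mu^y_{g_t}.
\end{equation}
\end{lem}

\begin{proof}
Using a cutoff equal to one near the level set, we may assume that $\Psi$ has compact support in $x$. Differentiating $F(\Gamma T)=|\det\Gamma|F(T)$ at the identity gives
\begin{equation}\label{eq:euler}
\sum_iF_{ai}T_{bi}=F\,\delta_{ab}.
\end{equation}
For $T=Tg_t$, the Maurer--Cartan equation reads $\partial_t(TX_i)=X_iv_t+[TX_i,v_t]$. By \eqref{eq:euler} and nilpotency, $\sum F_{ai}[TX_i,v_t]^a=-F\operatorname{tr}(\operatorname{ad}v_t)=0$. Let $Y_a$ be the left invariant basis of $\M$ and let $h\in C_c^\infty(\M)$. We obtain
\[
\frac d{dt}\int F\,h(g_t)\,dx=\int\Big(\partial_tF+\sum_{a,i}F_{ai}X_iv_t^a\Big)h(g_t)\,dx+\int F\sum_av_t^a\,(Y_ah)(g_t)\,dx .
\]
We integrate by parts in $X_i$. Since $X_i[h(g_t)]=\sum_bT_{bi}(Y_bh)(g_t)$, the terms containing derivatives of $h$ cancel by \eqref{eq:euler}. By \eqref{eq:mug}, what remains is \eqref{eq:var} integrated against $h(y)\,dy$. Both sides of \eqref{eq:var} are continuous in $y$, so they are equal.
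\end{proof}

\subsection{A square function estimate}

We fix an even function $\phi\in C_c^\infty(B(0,1))$ with $\phi\ge0$ and $\int\phi=1$. For a function $u$ with values in a vector space, we set
\begin{equation}\label{eq:moll}
u_r(x)=\int u(x\delta_rw)\,\phi(w)\,dw .
\end{equation}
Let $\|\cdot\|_*$ be the norm of $L^2(\G\times(0,\infty),dx\,dr/r)$. We need the following $L^2$ form of Dorronsoro's theorem, see \cite{Dor,FO,Ryoo}, and we include a short proof.

\begin{lem}\label{l:sq}
If $u$ is Lipschitz with compact support and $\|w\|\le R$, then
\[
\big\|\nabla u_r(x\delta_rw)-\nabla u_r(x)\big\|_*+\Big\|\frac{u(x\delta_rw)-u(x)}r-\nabla u_r(x)\,w^{(1)}\Big\|_*\le C_R\|\nabla u\|_{L^2}.
\]
\end{lem}

\begin{proof}
The components of $\partial_ru_r$ and $r\nabla^2u_r$ have the form $r^{-1}\int u(x\delta_rz)\psi(z)\,dz$ with $\psi\in C^\infty_c(\G)$. The mollification \eqref{eq:moll} fixes the functions $1,z_1,\dots,z_m$, so $\psi$ is orthogonal to them. Since $\int\psi=0$, the function $\psi$ is the divergence of a compactly supported smooth field. Since $V_1$ generates the algebra, it follows that $\psi=\sum_{i\le m}X_i\psi_i$ with $\psi_i\in C_c^\infty(\G)$. Moreover $\int\psi_i=-\int z_i\psi=0$. Our expression therefore equals $-\sum_i\int(X_iu)(x\delta_rz)\psi_i(z)\,dz$, and the Littlewood--Paley inequality for kernels of mean zero \cite[Chapter~7]{FS} gives
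\[
\|\partial_ru_r\|_*+\|r\nabla^2u_r\|_*\le C\|\nabla u\|_{L^2}.
\]
As $(u_r-u)/r=\int_0^1(\partial_su_s)|_{s=tr}\,dt$, we have $\|(u_r-u)/r\|_*\le\|\partial_ru_r\|_*$. So we may replace $u$ by $u_r$ in the difference quotient. Both functions in the statement are then bounded by $C_R\int_0^1r|\nabla^2u_r|(x\delta_r\gamma(t))\,dt$, where $\gamma$ is a geodesic from $0$ to $w$. Minkowski's inequality and the right invariance of $dx$ conclude the proof.
\end{proof}

\section{Blow-up of regular level sets}

In this section $A:\G\to\R^k$ is a surjective h-homomorphism, $\W=\ker A$ and $\lambda=\lambda_\W$. We write $\mu_g$ for $\mu_g^0$. Constants $C$ depend only on $\G$ and $A$, and any other dependence is shown by a subscript.

\begin{deff}
A measure $\nu$ is \emph{$\eta$-flat at $(x,r)$} if $|\nu^{x,r}(\varphi)-\lambda(\varphi)|\le\eta$ for every $1$-Lipschitz function $\varphi$ supported in $B(0,10)$.
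\end{deff}

The main technical result is an estimate for smooth level sets that depends only on the first horizontal derivatives.

\begin{teo}[Uniform flatness]\label{t:flat}
Let $\W$ be stratified or complemented. There are $C_0,\ep_0>0$ with the following property. If $f\in C^\infty(\G,\R^k)$, if $\nabla(f-A)$ has compact support and if $|\nabla(f-A)|\le\ep\le\ep_0$, then $\mu_f$ is $C_0\ep$-flat at $(x,r)$ for all $x\in f^{-1}(0)$ and $r>0$.
\end{teo}

\begin{proof}
Set $\Sigma=f^{-1}(0)$ and $\mu=\mu_f$. By \eqref{eq:J}, a linear change of coordinates in $\R^k$ does not affect $\mu$. We may therefore choose the bases so that $Az=z'$, where
\[
z'=(z_1,\dots,z_k),\qquad z''=(z_{k+1},\dots,z_m).
\]
We split $\nabla=(\nabla',\nabla'')$ accordingly. We have
\begin{equation}\label{eq:basic}
|f(z)-f(x)-z'+x'|\le\ep\,d_c(x,z),\qquad\dist(z,\Sigma)\le2|f(z)|.
\end{equation}
The second inequality follows by iterating $z\mapsto z\cdot(-f(z))$, with $\R^k\subset V_1$. Indeed, this step has length $|f(z)|$ and multiplies $|f|$ by at most $\ep$. Our assumptions are invariant under the rescalings $f\mapsto r^{-1}f(x\delta_r\,\cdot)$.

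Let $\V\subset V_1$ be a linear complement of $\W$, identified with $\R^k$ through $A$. The diffeomorphism $(w,v)\mapsto wv$ carries $\lambda\otimes dv$ to Lebesgue measure. In a region where each mapping $v\mapsto g(wv)$ has a single nondegenerate zero $v(w)$, formula \eqref{eq:mug} gives
\begin{equation}\label{eq:graph}
\mu_g(\varphi)=\int\frac{\varphi\,Jg}{|\det\partial_vg|}\big(w\,v(w)\big)\,d\lambda(w).
\end{equation}
If $\W$ is complemented, we can take for $\V$ a subgroup. Then $\partial_v$ is a horizontal derivative, so $|\partial_vf-\mathrm{Id}|\le C\ep$. If $0\in\Sigma$, we also have $|v(w)|\le C\ep\|w\|$. Thus \eqref{eq:graph} proves the theorem in this case.

From now on $\W$ is stratified. With $\V=\W^\perp$, formula \eqref{eq:graph} only gives the following criterion, which involves all first derivatives.
\begin{itemize}
\item[(F)] Let $0<\kappa<1$ and let $\eta$ be small, depending on $\kappa$. Assume that $g-A$ has Euclidean $C^1$ norm at most $\eta$ on $\{z\in B(0,20):|z'|<\kappa\}$, and that this set contains all zeros of $g$ in $B(0,10)$. Then $\mu_g$ is $C\eta$-flat at $(0,1)$.
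\end{itemize}
The derivatives $X_if$ are bounded, and rescaling multiplies them by $r^{n_i-1}$. By (F), there is $r_0>0$, depending on $f$ and $\ep$, such that $\mu$ is $C\ep$-flat at $(x,r)$ for $x\in\Sigma$ and $r\le r_0$. We shall prove that the hypothesis
\begin{equation}\label{eq:H}
\mu\text{ is $\sqrt\ep$-flat at $(x,r)$ for all $x\in\Sigma$ and }r\le1
\end{equation}
implies that $\mu$ is $C_0\ep$-flat at $(x,2)$ for all $x\in\Sigma$. If $C_0\ep_0\le\sqrt{\ep_0}$, rescaling then doubles the range of good radii, and the theorem follows by induction.

Assume \eqref{eq:H}. Together with a covering argument, it yields
\begin{equation}\label{eq:ahl}
C^{-1}r^N\le\mu(B(x,r))\le Cr^N\qquad\text{for }x\in\Sigma,\ r\le100 .
\end{equation}
We shall use a parameter $M\ge2500$, to be fixed in Step 4 depending only on $\G$ and $A$. The number $\ep_0$ is chosen small after $M$.

\medskip
\textbf{Step 1: approximating level sets.}
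Let $\cA$ be the affine space of mappings $\ell(z)=z'-Pz''-c$, where $P$ is a matrix and $c\in\R^k$. It is invariant under rescalings. Fix $\psi\in C_c^\infty(B(0,3))$ with $\psi\ge0$ and $\psi=1$ on $B(0,2)$. For $r\le1$ and $y\in U_r=\{\dist(\cdot,\Sigma)<r\}$, let $f_r(y)$ be the value at $y$ of the element of $\cA$ that minimizes
\[
\int\psi(\delta_{1/r}(y^{-1}z))\,|\ell(z)|^2\,d\mu(z).
\]
To solve this least squares problem, put $e(z)=(1,(z''-y'')/r)$ and let $\Gamma$ be the Gram matrix of the components of $e$ for the weighted measure above. The weight equals one on a ball $B(x,r)$ with $x\in\Sigma$, so \eqref{eq:H} gives $\Gamma\ge C^{-1}r^N$. For every $\ell\in\cA$ we then have
\[
f_r(y)=\ell(y)-\int\psi(\delta_{1/r}(y^{-1}z))\,\langle\Gamma^{-1}e(z),e(y)\rangle\,\ell(z)\,d\mu(z).
\]
Thus $f_r(y)$ is smooth in $(y,r)$. Differentiating the kernel, we obtain
\begin{equation}\label{eq:ls}
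|\partial_rf_r|+r^{j-1}|\nabla^j(f_r-\ell)|\le C_j\Big(r^{-N-2}\int_{B(x,4r)}|\ell|^2\,d\mu\Big)^{1/2}\quad\text{on }B(x,r)
\end{equation}
for all $x\in\Sigma$, $\ell\in\cA$ and $j\ge0$. We define
\[
b(x,r)^2=\min_{\ell\in\cA}\ r^{-N-2}\int_{B(x,4r)}|\ell|^2\,d\mu,\qquad
S=\sup_{x_0\in\Sigma}\int_0^1\int_{B(x_0,1)}b(x,r)^2\,d\mu(x)\,\frac{dr}r .
\]
Taylor's formula for $f$ gives $b(x,r)\le C_fr$, hence $S<\infty$. By a covering argument, the same integral over $B(x_0,100)$ is at most $CS$. Our aim is to show that $S\le C\ep^2$.

The choice $\ell(z)=z'-x'$, together with \eqref{eq:basic} and \eqref{eq:ls}, gives $b\le C\ep$ and
\[
|f_r-f|\le C\ep r,\qquad|X_i(f_r-A)|\le C\ep\,r^{1-n_i}\qquad\text{on }U_r .
\]
In particular, $\mu_r=\mu_{f_r}$ is concentrated on $U_{C\ep r}$. By \eqref{eq:basic} and (F) with $\kappa=1/(4\Lambda)$,
\begin{equation}\label{eq:murflat}
\mu_r\text{ is $C_\Lambda\ep$-flat at }(x,\Lambda r)\qquad\text{for }x\in\Sigma,\ \Lambda\in\{1,2,M\}.
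\end{equation}
The \emph{slope} of a mapping $g$ is $P[g]=-(\nabla'g)^{-1}\nabla''g$. It is unchanged when $\nabla g$ is multiplied on the left by an invertible matrix. Writing $P_r=P[f_r]$, we get from \eqref{eq:ls}
\begin{equation}\label{eq:fr}
|P_r|\le C\ep,\qquad|\partial_rf_r|+r|\nabla^2f_r|+r|\nabla P_r|\le Cb(x,r)\qquad\text{on }B(x,r).
\end{equation}
Finally, $\mu_t(B(x,t))\le Ct^N$ for $x\in\Sigma$, and $\mu(B(y,t))\ge C^{-1}t^N$ for $y$ in the support of $\mu_t$. So if $0\le H_0(y)\le H(x)$ whenever $x\in\Sigma$ and $d_c(x,y)<t$, then Fubini's theorem gives
\begin{equation}\label{eq:transfer}
\int_{B(x_0,R)}H_0\,d\mu_t\le C\int_{B(x_0,R+1)}H\,d\mu .
\end{equation}

\medskip
\textbf{Step 2: upper bound for the oscillation of the slope.}
We claim that for $x_0\in\Sigma$,
\begin{equation}\label{eq:upper}
\int_0^1\int_{B(x_0,3)}|P_{r/M}-P_r|^2\,d\mu_{r/M}\,\frac{dr}r\le C(\ep^2+\ep S)\log M+CS .
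\end{equation}
Let $\chi$ be a smooth cutoff equal to one on $B(x_0,3)$ and supported in $B(x_0,4)$. For fixed $r$ and $t\le r$, set
\[
\cE(t)=\int\chi|P_t|^2\,d\mu_t,\qquad I_r(t)=\int\chi\big(2\langle P_t,P_r\rangle-|P_r|^2\big)\,d\mu_t .
\]
Then $0\le\cE\le C\ep^2$ and $I_r(r)=\cE(r)$. Therefore
\begin{equation}\label{eq:tele}
\int\chi|P_{r/M}-P_r|^2\,d\mu_{r/M}=\cE(r/M)-\cE(r)+\int_{r/M}^rI_r'(t)\,dt .
\end{equation}
Lemma~\ref{l:var} applies to $I_r$, and only horizontal derivatives occur in \eqref{eq:var}. Using \eqref{eq:fr} and \eqref{eq:transfer}, we get
\begin{align*}
|I_r'(t)|&\le C\int_{B(x_0,4)}|\partial_tf_t|\,\big(|P_r|+|\nabla P_r|+|P_r||\nabla^2f_t|\big)\,d\mu_t\\
&\le C\int_{B(x_0,5)}\Big(\ep^2+\frac{b(x,t)^2+b(x,r)^2}r+\ep\,\frac{b(x,t)^2}t\Big)\,d\mu(x).
\end{align*}
We integrate \eqref{eq:tele} against $dr/r$ on $(\tau,1)$. The terms with $\cE$ telescope and contribute at most $C\ep^2\log M$. The three terms in the bound for $I_r'$ contribute at most $C\ep^2$, $CS$ and $C\ep S\log M$; for the second one we use $\int_t^\infty r^{-2}dr=1/t$. Letting $\tau\to0$ proves \eqref{eq:upper}.

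\medskip
\textbf{Step 3: lower bound for the oscillation of the slope.}
We claim that for $x\in\Sigma$ and $r\le1$,
\begin{equation}\label{eq:lower}
\begin{split}
\int_{r/M}^{r/50}\int_{B(x,r/50)}b(z,s)^2\,d\mu(z)\frac{ds}s\le{}&C\int_{B(x,r)}|P_{r/M}-P_r|^2\,d\mu_{r/M}\\
&+C\int_{B(x,r)}b(z,r/M)^2\,d\mu(z)+Cr^Nb(x,r)^2,
\end{split}
\end{equation}
with $C$ independent of $M$. We rescale so that $x=0$ and $r=1$. Put $\rho=1/M$ and $b_0=b(0,1)$, and let $\ell\in\cA$ realize $b_0$. By \eqref{eq:basic}, the function $g=\ell-f_\rho$ is defined on
\[
Y=\{y\in B(0,1):|y'|<\rho/4\}\subset U_\rho .
\]
By \eqref{eq:ls}, on $Y$ we have
\[
|g|+|\nabla g|+|\nabla^2g|\le C_Mb_0,\qquad|g(y)|^2\le C\rho^{-N}\int_{B(y,5\rho)}|\ell|^2\,d\mu .
\]
The second bound and Fubini's theorem give $\int_{B(0,1)}|g|^2\,d\lambda\le Cb_0^2$.

The measures $\mu$, $\mu_\rho$ and $\lambda$ are $C_M\sqrt\ep$-flat at $(0,1)$, and within $B(0,1)$ they are concentrated on $\{|y'|\le C\ep\}$. Let $\nu,\nu'$ be any two of them, and let $|h|+|\nabla h|\le C_Mb_0$ on $Y$. Testing with $|h|^2$ times Lipschitz cutoffs, we obtain
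\begin{equation}\label{eq:compare}
\int_{B(z,s)}|h|^2\,d\nu\le\int_{B(z,2s)}|h|^2\,d\nu'+C_M\sqrt\ep\,b_0^2\qquad\text{if }s\ge\rho,\ B(z,2s)\subset B(0,1).
\end{equation}

The definition of the slope gives $\nabla''g=P_\rho-P[\ell]-(\nabla'g)P_\rho$. By \eqref{eq:ls}, we also have $|P_1-P[\ell]|\le Cb_0$ on $B(0,1)$. Hence
\[
|\nabla''g|\le|P_\rho-P_1|+(C+C_M\ep)\,b_0\qquad\text{on }Y.
\]
Let $u$ be the product of $g|_\W$ with a fixed smooth cutoff, equal to one on $B(0,1/4)$ and supported in $B(0,1/2)$. Applying \eqref{eq:compare} to $h=\nabla''g$, we get
\begin{equation}\label{eq:gradu}
\int|\nabla''u|^2\,d\lambda\le C\int_{B(0,1)}|P_\rho-P_1|^2\,d\mu_\rho+Cb_0^2 .
\end{equation}

Now $\W$ is a stratified group with horizontal gradient $\nabla''$, so Lemma~\ref{l:sq} applies in $\W$. Let $u_s$ be the mollification of $u$ in $\W$. For $w\in\W$ put
\[
a_{w,s}(y)=u(w)+\nabla''u_s(w)(y''-w''),\qquad H(w,s)=s^{-N-2}\int_{B(w,10s)}|u-a_{w,s}|^2\,d\lambda .
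\]
Integrating the square of the estimate of Lemma~\ref{l:sq} over $\W\cap B(0,10)$, we find
\begin{equation}\label{eq:dorW}
\int_0^\infty\int H(w,s)\,d\lambda(w)\,\frac{ds}s\le C\int|\nabla''u|^2\,d\lambda .
\end{equation}

Let $z\in\Sigma\cap B(0,1/50)$, $\rho\le s\le1/50$ and $w\in\W\cap B(z,s)$. Then $B(z,4s)\subset B(w,5s)$ and $B(w,10s)\subset B(0,1/4)$. We test $b(z,s)$ with $\ell-a_{w,s}=f_\rho+(g-a_{w,s})$, which belongs to $\cA$. The coefficients of $a_{w,s}$ are bounded by $C_Mb_0$, so \eqref{eq:compare} applies to $h=g-a_{w,s}$ and gives
\[
b(z,s)^2\le2s^{-N-2}\int_{B(z,4s)}|f_\rho|^2\,d\mu+2H(w,s)+C_M\sqrt\ep\,b_0^2 .
\]
We average over $w$, noting that $\lambda(B(z,s))\ge C^{-1}s^N$ because $\dist(z,\W)\le\ep$. We then integrate in $z$ and $s$. By \eqref{eq:ahl} and \eqref{eq:dorW}, the left-hand side of \eqref{eq:lower} is at most
\[
C\rho^{-2}\int_{B(0,1/2)}|f_\rho|^2\,d\mu+C\int|\nabla''u|^2\,d\lambda+b_0^2 .
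\]
By \eqref{eq:ls}, we have $\int_{B(z,\rho)}|f_\rho|^2\,d\mu\le C\rho^{N+2}b(z,\rho)^2$ for $z\in\Sigma$. So the first term is at most $C\int_{B(0,1)}b(z,\rho)^2\,d\mu(z)$. Together with \eqref{eq:gradu}, this proves \eqref{eq:lower}.

\medskip
\textbf{Step 4: conclusion.}
We integrate \eqref{eq:lower} against $r^{-N}d\mu(x)\,dr/r$ on $B(x_0,2)\times(0,1)$. On the left, each scale $s\le1/M$ is counted for all $r\in[50s,Ms]$. Using \eqref{eq:ahl} and \eqref{eq:upper}, we get
\[
\log\frac M{50}\int_0^{1/M}\int_{B(x_0,1)}b^2\,d\mu\,\frac{ds}s\le C(\ep^2+\ep S)\log M+CS .
\]
The scales in $[1/M,1]$ contribute at most $C\ep^2\log M$ to $S$. Therefore
\[
S\le C\ep^2\log M+C\Big(\ep+\frac1{\log M}\Big)S .
\]
We now fix $M$ so that $C/\log M\le1/4$. Since $S$ is finite, we conclude that $S\le C\ep^2$.

Let $\varphi$ be $1$-Lipschitz and supported in $B(x_0,20)$. We apply Lemma~\ref{l:var} to smooth approximations of $\varphi$. By \eqref{eq:fr} and \eqref{eq:transfer}, for every $\tau\in(0,1)$,
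\[
|\mu_1(\varphi)-\mu_\tau(\varphi)|\le C\int_\tau^1\int_{B(x_0,22)}\Big(b(x,t)+\frac{b(x,t)^2}t\Big)\,d\mu(x)\,dt\le C\ep .
\]
For $\tau\le r_0$, both $\mu$ and $\mu_\tau$ are $C\ep$-flat at $(x,\tau)$ for all $x\in\Sigma$. By \eqref{eq:ahl}, a partition of unity splits $\varphi$ on $U_\tau$ into at most $C\tau^{-N}$ functions, each $C/\tau$-Lipschitz and supported in a ball $B(x,10\tau)$ with $x\in\Sigma$. Hence $|\mu_\tau(\varphi)-\mu(\varphi)|\le C\ep$. Finally, $\mu_1$ is $C\ep$-flat at $(x_0,2)$ by \eqref{eq:murflat}. So the same is true of $\mu$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:area}]
Let $m_\tau$ be the measure with density $(\omega_k\tau^k)^{-1}J_Hf\,\mathbf 1_{\{|f|<\tau\}}$. Fix $x\in\Sigma$ and put $A=Df(x)$ and $\lambda=\lambda_{\ker A}$. Let $\varphi$ be Lipschitz and supported in $B(0,R)$, with $R\ge1$, and let $\chi$ be a smooth cutoff equal to one on this ball. For small $r$, the mapping
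\[
g=A+\chi\,\big(r^{-1}f(x\delta_r\,\cdot)-A\big)
\]
satisfies $g(0)=0$ and $|\nabla(g-A)|\le\ep(r)$, where $\ep(r)\to0$ as $r\to0$. Averaging left translates of $g-A$, we obtain smooth mappings $g_j$ with the same gradient bound, such that $g_j\to g$ and $\nabla g_j\to\nabla g$ uniformly.

By \eqref{eq:basic}, there is $x_{j,y}\in g_j^{-1}(y)$ with $\|x_{j,y}\|\le C|g_j(0)-y|$. For large $j$ and small $|y|$, Theorem~\ref{t:flat} applied to $g_j-y$ at $(x_{j,y},R)$ gives
\[
\Big|\mu_{g_j}^y(\varphi)-\int\varphi(x_{j,y}w)\,d\lambda(w)\Big|\le C_\varphi\,\ep(r).
\]
The integral tends to $\lambda(\varphi)$ as $j\to\infty$ and $y\to0$. We insert this in \eqref{eq:mug}, with $h\ge0$ continuous and supported in $\{|y|<\tau/r\}$. We let $j\to\infty$, and then let $h$ increase to the indicator of this ball. The result is
\begin{equation}\label{eq:mtau}
\limsup_{\tau\to0}|m_\tau^{x,r}(\varphi)-\lambda(\varphi)|\le C_\varphi\,\ep(r).
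\end{equation}

In particular, as $\tau\to0$ the measures $m_\tau$ stay bounded near each point of $\Sigma$. They eventually vanish near every other point of $\Omega$. So every sequence $\tau_j\to0$ has a subsequence along which $m_{\tau_j}$ converges weakly to a Radon measure $\mu$ concentrated on $\Sigma$. By \eqref{eq:mtau}, we have $\mu^{x,r}\rightharpoonup\lambda_{\ker Df(x)}$ at every $x\in\Sigma$. Thus the support of $\mu$ is $\Sigma$, and Lemma~\ref{l:blow} gives $\mu=\beta_d(\ker Df)\,\cS^N\res\Sigma$. The limit does not depend on the sequence, and \eqref{eq:area} follows.
\end{proof}

\section{Blow-up of almost every level set}

In this section we prove Theorem~\ref{t:coarea}. A Lipschitz mapping extends to the closure of its domain, and negligible subsets of the domain can be ignored by Theorem~\ref{t:known}. We may therefore assume that $E$ is compact. We extend $f$ to $\G$ by composing it with a Borel nearest point projection onto $E$. Then
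\[
d_c(f(x),f(z))\le C\big(d_c(x,z)+\dist(x,E)\big).
\]
In this section constants may depend on $f$ and $E$. The difference quotients
\[
D_w(x,r)=\delta_{1/r}\big(f(x)^{-1}f(x\delta_rw)\big)\in\M
\]
satisfy
\begin{equation}\label{eq:cocycle}
D_{zw}(x,r)=D_z(x,r)\,D_w(x\delta_rz,r).
\end{equation}
We equip $\cU=\{(x,r):\dist(x,E)<5r,\ r<1\}$ with the measure $dx\,dr/r$. The next lemma extends Lemma~\ref{l:sq} to noncommutative targets.

\begin{lem}\label{l:hom}
There is a bounded Borel family of layer-preserving linear maps $L=L(x,r):\G\to\M$ such that the bounded function
\[
b(x,r)=\int_{B(0,3)}|D_w-Lw|\,dw+\int_{B(0,1)}\int_{B(0,1)}|L(zw)-(Lz)(Lw)|\,dz\,dw
\]
belongs to $L^2(\cU)$.
\end{lem}

\begin{proof}
All the functions of $(x,r)$ considered below are bounded on each of the sets $\cU_\Lambda=\{\dist(x,E)<\Lambda r,\ r<\Lambda\}$. We write $F\equiv F'$ if $F-F'\in L^2(\cU)$, with bounds that are uniform when the parameters range in bounded sets. This relation is preserved by polynomial operations. Since $\cU_\Lambda\setminus\cU$ has finite measure, it is also preserved by the substitutions $(x,r)\mapsto(x\delta_rz,r)$.

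Let $u$ be a compactly supported Lipschitz extension of $f^{(1)}|_E$. Put $a(x,r)=\nabla u_r(x)$, which is a bounded family of linear maps from $V_1$ to the first layer of $\M$. We have $|u-f^{(1)}|\le C\dist(\cdot,E)$, and integrating first in $r$ shows that $\dist(x,E)/r\equiv0$. Lemma~\ref{l:sq} then gives
\begin{equation}\label{eq:first}
D_w^{(1)}\equiv a\,w^{(1)},\qquad a(x\delta_rz,r)\equiv a(x,r).
\end{equation}

Let $w\in V_1$. We prove by induction that $D_w^{(j)}\equiv0$ for $j\ge2$. Since $ww=\delta_2w$, identity \eqref{eq:cocycle} gives $\delta_2D_w(x,2r)=D_w(x,r)D_w(x\delta_rw,r)$. Its $j$-th layer reads
\[
2^jD_w^{(j)}(x,2r)=D_w^{(j)}(x,r)+D_w^{(j)}(x\delta_rw,r)+R_j .
\]
Here $R_j$ is a polynomial in the lower layers of the two factors, and it vanishes when both factors equal the same horizontal vector. By \eqref{eq:first} and the inductive hypothesis, $R_j\equiv0$. Let $I_\tau<\infty$ be the $L^2$ norm of $D_w^{(j)}$ on $\cU\cap\{r>\tau\}$. The maps $(x,r)\mapsto(x,2r)$ and $(x,r)\mapsto(x\delta_rw,r)$ preserve the measure. They change this domain by a subset of some $\cU_\Lambda$ whose measure is bounded independently of $\tau$. Hence $2^jI_\tau\le2I_\tau+C$, and $I_\tau$ stays bounded as $\tau\to0$. We have proved that $D_w\equiv aw$ for $w\in V_1$.

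Let $\mathbb F$ be the free nilpotent group on $V_1$ whose step is the larger of the steps of $\G$ and $\M$. Let $\pi:\mathbb F\to\G$ and $\hat a:\mathbb F\to\M$ be the h-homomorphisms extending the identity of $V_1$ and $a$, respectively. Each $\xi$ in a bounded subset of $\mathbb F$ is a product of a fixed number of bounded horizontal vectors, \cite[Lemma~1.40]{FS}. So \eqref{eq:cocycle} and \eqref{eq:first} give $D_{\pi\xi}\equiv\hat a\xi$.

Choose a layer-preserving linear right inverse $\sigma$ of $\pi$ and set $L=\hat a\circ\sigma$. Taking $\xi=\sigma w$ gives $D_w\equiv Lw$. Taking $\xi=(\sigma z)(\sigma w)$ gives $L(zw)\equiv D_{zw}\equiv(Lz)(Lw)$. Minkowski's inequality concludes the proof.
\end{proof}

We mollify by centres of mass, as in \cite{KMX}. For a locally bounded Borel mapping $F:\G\to\M$, let $F_s(z)$ be the solution $y$ of
\[
\int y^{-1}F(z\delta_sw)\,\phi(w)\,dw=0 .
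\]
This equation is solved uniquely, one layer at a time. The solution is a polynomial in finitely many moments $\int\mathsf p(F(\xi))\,s^{-Q}\phi(\delta_{1/s}(z^{-1}\xi))\,d\xi$, where each $\mathsf p$ is a polynomial. Hence $F_s(z)$ is smooth in $(z,s)$. Moreover, for $F$ and $F'$ in a uniformly bounded family,
\begin{equation}\label{eq:com}
\|F_s(z)-F'_s(z)\|_{C^2(B(0,R)\times(1/2,2))}\le C_R\|F-F'\|_{L^1(B(0,R+2))}.
\end{equation}
The construction commutes with left translations and dilations. Therefore
\[
\tilde f^{x,r}_s(z)=\delta_{1/r}\big(f(x)^{-1}f_{rs}(x\delta_rz)\big)
\]
is the mollification of $w\mapsto D_w(x,r)$.

\begin{lem}\label{l:moll}
For $(x,r)\in\cU$, the velocity of $s\mapsto\tilde f_s^{x,r}$ and the derivatives $X_i(T\tilde f_s^{x,r})$ are bounded by $Cb(x,r)$ at $(z,s)=(0,1)$.
\end{lem}

\begin{proof}
The polynomial $L(zw)-(Lz)(Lw)$ has bounded degree, so its coefficients are $O(b)$. Since $\phi$ is even, the centre of mass of $w\mapsto(Lz)(L\delta_sw)$ is $Lz$. Comparing moments with those of $w\mapsto L(z\delta_sw)$, we see that $L_s(z)-Lz$ is a polynomial in $(z,s)$ with coefficients $O(b)$. By \eqref{eq:com}, it follows that $\tilde f_s^{x,r}(z)=Lz+O(b)$ in $C^2$ near $(0,1)$. It remains to note that $(Lz)^{-1}L(zw)-Lw$ also has coefficients $O(b)$, so that $TL(z)=L+O(b)$ in $C^1$ near $0$.
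\end{proof}

At a density point $x$ of $E$ we have $\dist(z,E)=o(d_c(x,z))$. Hence $D_w(x,r)\to Df(x)w$ as $r\to0$, locally uniformly in $w$, for a.e.\ $x\in E$. We call a compact set $K\subset E$ \emph{admissible} if $Df$ is continuous and surjective on $K$ and this convergence is uniform for $x\in K$.

\begin{teo}[Blow-up of almost every level set]\label{t:K}
Let $K$ be admissible. For a.e.\ $y\in\M$ there is a finite measure $\nu^y$, concentrated on $K\cap f^{-1}(y)$, with the following properties.
\begin{enumerate}
\item $\int_\M\nu^y(\varphi)\,dy=\int_K\varphi\,J(Df)\,dx$ for all $\varphi\in C_c(\G)$.
\item $(\nu^y)^{x,R}\rightharpoonup\lambda_{\ker Df(x)}$ as $R\to0$, for all $x\in K\cap f^{-1}(y)$ outside a Borel set $Z$ with $\nu^y(Z)=\cS^N(Z)=0$.
\end{enumerate}
\end{teo}

\begin{proof}
Constants may now also depend on $K$. Put $\varrho=\dist(\cdot,K)$. Mollification fixes h-homomorphisms, so \eqref{eq:com} gives
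\begin{equation}\label{eq:conv}
\tilde f_s^{x,r}(z)\to Df(x)z\quad\text{in }C^2\big(B(0,6)\times(\tfrac12,2)\big)\text{ as $r\to0$, uniformly for }x\in K.
\end{equation}
By \eqref{eq:J} and \eqref{eq:scale}, there is $r_0\in(0,1)$ with the following properties for $r\le r_0$. On $\{\varrho<5r\}$ we have $C^{-1}\le Jf_r\le C$. The measures $\mu_r^y=\mu^y_{f_r}$ on this open set satisfy $\mu_r^y(B(x,5r))\le Cr^N$ for all $x\in K$ and $y\in\M$. On the same set the rescaled velocity $\delta_{1/r}(rv_r)$ of $f_r$ is bounded by $\alpha(r)$, where $\alpha$ is nondecreasing and $\alpha(r)\to0$ as $r\to0$.

\medskip
\textbf{Step 1: construction of $\nu^y$.}
Let $\zeta_0$ be smooth and nonincreasing, equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. Put $\zeta(x,r)=\zeta_0(\varrho_r(x)/r)$, with $\varrho_r$ as in \eqref{eq:moll}. Since $|\varrho_r-\varrho|\le r$, we have $\zeta=1$ where $\varrho\le r$ and $\zeta=0$ where $\varrho\ge4r$. Moreover
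\[
r|\partial_r\zeta|+\sum_ir^{n_i}|X_i\zeta|\le C\,\mathbf 1_\cT,\qquad\cT=\{(x,r):r\le\varrho(x)\le4r,\ r\le r_0\}.
\]
The set $\cT$ has finite measure for $dx\,dr/r$. We define measures on $\G$ and on $\G\times(0,r_0)$ by
\[
\nu_r^y=\zeta(\cdot,r)\,\mu_r^y,\qquad d\sigma^y=(b^2+\mathbf 1_\cT)\,d\mu_r^y\,\frac{dr}r .
\]
By \eqref{eq:mug} and Lemma~\ref{l:hom}, the total mass $\|\sigma^y\|$ is an integrable function of $y$.

We apply Lemma~\ref{l:var} to $f_r$ and $\Psi=\zeta\varphi$, where $\varphi(x,r)$ is smooth. By \eqref{eq:J}, the sum in \eqref{eq:var} at $(x,r)$, multiplied by $r$, equals the corresponding sum for $\tilde f_s^{x,r}$ and $\Psi(x\delta_r\,\cdot,r)$ at $(0,1)$. In the latter, the terms where $X_i$ falls on a derivative of $J$ are $O(b^2|\Psi|)$ by Lemma~\ref{l:moll}. This gives
\begin{equation}\label{eq:key}
\Big|r\frac d{dr}\nu_r^y(\varphi)-\nu_r^y(r\partial_r\varphi)\Big|\le C\alpha(r)\int\sum_ir^{n_i}|X_i\varphi|\,d\nu_r^y+C\int|\varphi|\,(b^2+\mathbf 1_\cT)\,d\mu_r^y .
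\end{equation}

With $\varphi=1$ we get $\sup_r\nu_r^y(\G)\le\nu_{r_0}^y(\G)+C\|\sigma^y\|$, which is integrable in $y$. Suppose that $\|\sigma^y\|<\infty$. For $\varphi\in C_c^\infty(\G)$, estimate \eqref{eq:key} then shows that $\frac d{dr}\nu_r^y(\varphi)$ is integrable on $(0,r_0)$. So $\nu_r^y$ has a weak limit $\nu^y$ as $r\to0$. Every point in the support of $\nu_r^y$ is within $4r$ of some $x\in K$ with $d_c(f(x),y)\le Cr$. Hence $\nu^y$ is concentrated on $K\cap f^{-1}(y)$. By dominated convergence, \eqref{eq:mug} and \eqref{eq:conv},
\[
\int\nu^y(\varphi)\,dy=\lim_{r\to0}\int\varphi\,\zeta(\cdot,r)\,Jf_r\,dx=\int_K\varphi\,J(Df)\,dx .
\]
This proves (1). From now on we fix $y$ with $\|\sigma^y\|<\infty$ and omit it from the notation.

\medskip
\textbf{Step 2: an upper bound on balls.}
Put $\hat B(x,R)=B(x,R)\times(0,R)$. We claim that
\begin{equation}\label{eq:balls}
\nu_r(B(x,R))\le CR^N+C\sigma(\hat B(x,C_1R))\qquad\text{for }x\in K,\ r\le R\le r_0,
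\end{equation}
for some $C_1\ge1$. The same bound then holds for $\nu$.

Let $\mathsf n\le\|\cdot\|$ be homogeneous of degree one, and smooth and positive away from $0$. We use \eqref{eq:key} with
\[
\varphi(z,r)=\zeta_0\big((\mathsf n(x^{-1}z)-C_2r)/R\big).
\]
Where $\zeta_0'\ne0$ we have $\mathsf n(x^{-1}z)\ge R\ge r$. Thus $\sum_ir^{n_i}|X_i\varphi|\le C\frac rR|\zeta_0'|$, whereas $r\partial_r\varphi=C_2\frac rR|\zeta_0'|$. For large $C_2$ we obtain
\[
r\frac d{dr}\nu_r(\varphi)\ge-C\int\varphi\,(b^2+\mathbf 1_\cT)\,d\mu_r .
\]
We integrate from $r$ to $R$. The function $\varphi$ equals one on $B(x,R)$ and is supported in a ball $B(x,C_1R)$. A covering argument gives $\nu_R(B(x,C_1R))\le CR^N$, and \eqref{eq:balls} follows.

\medskip
\textbf{Step 3: the exceptional set.}
Put $h_x(R)=R^{-N}\sigma(\hat B(x,R))$ and $\Lambda=5C_1$. For $\kappa>0$, let $Z_\kappa$ be the set of $x\in K$ with $\limsup_{R\to0}h_x(R)>\kappa$. Each $x\in Z_\kappa$ has arbitrarily small radii $R$ such that
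\[
h_x(R)>\kappa\qquad\text{and}\qquad h_x(\Lambda R)\le2h_x(R).
\]
Otherwise, iterating $R\mapsto\Lambda R$ from smaller and smaller radii would make $h_x$ unbounded on a fixed interval $[R_1,\Lambda R_1]$, which is impossible since $\sigma$ is finite. For such radii, \eqref{eq:balls} gives
\[
R^N+\nu(B(x,5R))\le C_\kappa\,\sigma(\hat B(x,R)).
\]
By the $5r$-covering lemma, we can choose disjoint balls $B(x_j,R_j)$ of this kind, with $R_j<\tau$, such that the balls $B(x_j,5R_j)$ cover $Z_\kappa$. Then
\[
\sum_jR_j^N+\nu(Z_\kappa)\le C_\kappa\,\sigma(\G\times(0,\tau)),
\]
which tends to zero with $\tau$. So $Z=\bigcup_{\kappa>0}Z_\kappa$ satisfies $\nu(Z)=\cS^N(Z)=0$.

\medskip
\textbf{Step 4: the blow-up.}
Let $x\in K\setminus Z$ with $f(x)=y$, so that $h_x(R)\to0$. Let $\varphi\in C_c^\infty(B(0,1))$. We apply \eqref{eq:key} to $\varphi(\delta_{1/R}(x^{-1}\,\cdot))$ and integrate over $r\in(0,R)$. By \eqref{eq:balls},
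\[
|\nu^{x,R}(\varphi)-(\nu_R)^{x,R}(\varphi)|\le C_\varphi\,\alpha(R)\big(1+h_x(C_1R)\big)+C_\varphi\,h_x(R)\to0 .
\]
Since $\zeta(\cdot,R)=1$ on $B(x,R)$, formula \eqref{eq:scale} gives $(\nu_R)^{x,R}(\varphi)=\mu_g^0(\varphi)$ with $g=\tilde f_1^{x,R}$. By \eqref{eq:conv}, this tends to $\lambda_{\ker Df(x)}(\varphi)$. The limit measure is invariant under rescaling, so the convergence extends to all test functions. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:coarea}]
If $K$ is admissible, Theorem~\ref{t:K} and Lemma~\ref{l:blow} give
\[
\nu^y=\beta_d(\ker Df)\,\cS^N\res\big(K\cap f^{-1}(y)\big)\qquad\text{for a.e. }y .
\]
Property (1) of Theorem~\ref{t:K} and a monotone class argument yield \eqref{eq:coarea} for Borel functions $h$ that vanish outside $K$, including the measurability of the inner integral. By the theorems of Lusin and Egorov, the set where $Df$ is surjective is, up to a negligible set, a countable disjoint union of admissible sets. By Theorem~\ref{t:known}, the rest of $E$ meets almost every level set in an $\cS^N$-negligible set. This proves the first assertion and \eqref{eq:coarea}.

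By \eqref{eq:coarea}, the quantity under the limit in \eqref{eq:areaae} is the average over $B(y,\tau)$ of the left-hand side, regarded as a function of $y$. So \eqref{eq:areaae} follows from Lebesgue's differentiation theorem in $\M$, applied to a countable dense family of functions $\varphi$.
\end{proof}

\section{The special case of Heisenberg groups}

We write $\H^n=H_1\oplus\R e_{2n+1}$, with product $xz=x+z+\frac12\omega(x^{(1)},z^{(1)})\,e_{2n+1}$, where $\omega$ is a symplectic form on $H_1$. A vertical subgroup of codimension $k$ has the form $\W=W_1\oplus\R e_{2n+1}$, where $W_1\subset H_1$ has dimension $2n-k=N-2$.

\begin{proof}[Proof of Theorem~\ref{t:heis}]
The subgroup $\W$ is stratified exactly when $\omega$ does not vanish on $W_1$, that is, when $\W$ is not commutative. This is an open condition. If $\W$ is commutative and $k\le n$, then $W_1$ is Lagrangian, and any Lagrangian complement of $W_1$ is a subgroup complementary to $\W$. So (2) implies (1) by Theorem~\ref{t:area}.

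Assume that (2) fails. Then $W_1$ is isotropic of dimension less than $n$, so there is a symplectic plane $\Pi\subset H_1$ with $\omega(\Pi,W_1)=0$. In particular $\Pi\cap W_1=\{0\}$. We identify $\Pi$ with $\mathbb C$ so that $\omega(z,z_*)=\operatorname{Im}(\bar zz_*)$.

\medskip
\textbf{Step 1: a lacunary curve.}
Let $c_j>0$ satisfy $c_0=1$ and $c_{j+1}/c_j\to1$, and put $r_j=(2^{-j}c_j)^{1/2}$. For $j\ge1$ choose $a_j\ge0$ and $\xi_j=\pm2^j$ such that $\frac12\xi_ja_j^2=c_{j-1}-c_j$. Then $a_j=o(r_j)$. Define
\[
z_j(s)=a_je^{\mathrm i\xi_js},\qquad z=\sum_jz_j,\qquad t(s)=s+\frac12\sum_{i\ne j}\int_0^s\omega(z_i,\dot z_j),
\]
and set $\gamma=z+t\,e_{2n+1}$. Since $|\xi_j|\le2|\xi_j-\xi_i|$, each integral is $O(a_ia_j)$. Hence both series converge uniformly. For $\sigma>0$, the vertical component of $\gamma(s)^{-1}\gamma(s+\sigma)$ is
\[
\Delta=\sigma-\frac12\sum_ja_j^2\sin(\xi_j\sigma)+\frac12\sum_{i\ne j}\int_s^{s+\sigma}\omega\big(z_i-z_i(s),\dot z_j\big).
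\]

Put $m_j=a_j\min\{1,2^j\sigma\}$. Each of the last integrals is $O(m_im_j)$. This is immediate if $2^j\sigma\le1$, it follows by integration by parts if $2^i\sigma\le1$, and otherwise it is the bound $O(a_ia_j)$. Let $2^{-l}\le\sigma<2^{1-l}$. Since $c_j/c_l\le C2^{|j-l|/2}$, we have $m_j\le C(a_j/r_j)\,2^{-|j-l|/4}\,r_l$. Therefore $\sum_jm_j=o(r_l)$ as $l\to\infty$. Moreover
\[
\frac12\sum_ja_j^2\sin(\xi_j\sigma)=\sigma\sum_{j\le l}(c_{j-1}-c_j)+O\Big(\sum_jm_j^2\Big)=\sigma(1-c_l)+o(r_l^2).
\]
We conclude that, uniformly in $s$ as $\sigma\to0$,
\begin{equation}\label{eq:curve}
\Delta=(1+o(1))\,\sigma c_l,\qquad|z(s+\sigma)-z(s)|=o(r_l).
\end{equation}
After a left translation we may assume that $\gamma(0)=0$.

\medskip
\textbf{Step 2: the level set.}
For a small $s_0>0$, let $\Sigma_0=\{\gamma(s)w:|s|\le s_0,\ w\in W_1\}$. The elements of $W_1$ commute with each other and with $\gamma(s)$. For $x=\gamma(s)w$ and $x_*=\gamma(s+\sigma)w_*$ in $\Sigma_0$, estimate \eqref{eq:curve} gives
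\begin{equation}\label{eq:dist}
C^{-1}(r_l+|w-w_*|)\le d_c(x,x_*)\le C(r_l+|w-w_*|).
\end{equation}
Let $A:\H^n\to\R^k$ be an h-homomorphism with kernel $\W$. By \eqref{eq:curve} and \eqref{eq:dist}, we have $|A(x^{-1}x_*)|=o(d_c(x,x_*))$ uniformly on the closed set $\Sigma_0$. This is the hypothesis of Whitney's extension theorem \cite[Theorem~6.8]{FSSC01} for the value $0$ and the differential $A$. So there is $f\in C^1_h(\H^n,\R^k)$ with $f=0$ and $Df=A$ on $\Sigma_0$.

We check that $f$ has no other zeros near $0$. Let $\Pi'\supset\Pi$ be a linear complement of $W_1$ in $H_1$. For $y$ near $0$, let $w$ be its component in $W_1$. By \eqref{eq:curve}, the vertical component of $\gamma(s)^{-1}$ changes sign at $s=0$. So the vertical component of $(\gamma(s)w)^{-1}y$ vanishes for some $s$ that tends to $0$ with $y$. The point $x=\gamma(s)w\in\Sigma_0$ then satisfies $x^{-1}y\in\Pi'$. Integrating along the horizontal segment from $x$ to $y$, we get $f(y)=A(x^{-1}y)+o(|x^{-1}y|)$ as $y\to0$. Since $A$ is injective on $\Pi'$, the equality $f(y)=0$ forces $y=x$. Thus, for a small ball $\Omega$ centred at $0$, the set $\Sigma=\Sigma_0\cap\Omega$ is the regular level set of $f|_\Omega$.

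\medskip
\textbf{Step 3: its measure.}
Let $l$ be large. By \eqref{eq:dist}, the set $\Sigma$ is covered by $C2^lr_l^{2-N}=Cc_lr_l^{-N}$ balls of radius $Cr_l$. Also, each neighbourhood $U$ of $0$ contains at least $C_U^{-1}c_lr_l^{-N}$ disjoint balls of radius $r_l/C$, centred on $\Sigma$, on which $|f|<r_l$.

First choose $(c_j)$ with $\liminf c_j=0$ and $\limsup c_j=\infty$. The coverings give $\cS^N(\Sigma)=0$. On the other hand, if $\varphi\ge0$ and $\varphi(0)>0$, the average in \eqref{eq:area} at $\tau=r_l$ is at least $C_\varphi^{-1}c_l$, which is unbounded. In particular (1) fails.

Next choose $c_j\to\infty$. Let $\nu$ be the image of Lebesgue measure under $(s,w)\mapsto\gamma(s)w$. By \eqref{eq:dist}, we have $\nu(B(x,r_l))\le C2^{-l}r_l^{N-2}=Cr_l^N/c_l$. Hence $\nu(B(x,r))=o(r^N)$ uniformly in $x$. It follows that $\cS^N$ is infinite on every set of positive $\nu$-measure, and so on every nonempty relatively open subset of $\Sigma$.
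\end{proof}

Finally, suppose that $d$ is multiradial, as is the Cygan--Kor\'anyi distance. Then $\beta_d$ takes a constant value $\omega_d(2n+1-k)$ on vertical subgroups of codimension $k$, see \cite[Section~2]{CM1}. Setting $\cS_d^{N}=\omega_d(2n+1-k)\,\cS^{N}$, formula \eqref{eq:coarea} becomes
\[
\int_Eh\,J_Hf\,dx=\int_{\R^k}\int_{f^{-1}(y)}h\,d\cS_d^{2n+2-k}\,dy
\]
for every measurable $E\subset\H^n$, every Lipschitz mapping $f:E\to\R^k$ and every $1\le k\le2n$.

\end{document}
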